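\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\U}{\mathcal U}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Finitely generated and simple quotients of ultraproducts and Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated or countable simple quotient of a nonprincipal countable ultraproduct of arbitrary groups is finite. The same holds for quotients of completely metrizable groups by dense normal subgroups. The proof also gives, without the classification of finite simple groups, the theorem of Nikolov and Segal that finitely generated quotients of compact groups are finite. We show that the quotients of nonprincipal countable ultraproducts are exactly the quotients of equationally compact groups, whatever the ultrafilter. Together these results answer Questions 16--18 of Bergman's paper on infinite direct products. Finally, we characterize countable cm-slender and n-slender groups algebraically and show that the two classes coincide.
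\end{abstract}

\maketitle

\section{Introduction}

Bergman \cite{B} studied when a homomorphism from an infinite direct product onto a group $B$ must depend on only finitely many coordinates. For countable $B$ he showed that, modulo the center, it factors through finitely many ultraproducts. This leaves the question of which groups are homomorphic images of ultraproducts. Following \cite{Co}, call $B$ a \emph{ui group} if it is a quotient of $\prod_{n\in\omega}G_n/\U$ for some groups $G_n$ and some nonprincipal ultrafilter $\U$ on $\omega$.

\subsection*{Previous results}
Bergman showed that compact groups are ui, and that the quotients of nonprincipal countable ultraproducts of abelian groups are the cotorsion groups. He asked the following.
\begin{itemize}
\item Is the class of images independent of $\U$? If not, are the classes for any two ultrafilters contained in the class for a third? (\cite[Questions 16, 17]{B}, \cite[20.10]{Kou}.)
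\item Can an infinite finitely generated Burnside group, or the finitary symmetric group on an infinite set, be ui? (\cite[Question 18]{B}, \cite[21.11]{Kou}.)
\end{itemize}
Corson \cite{Co} answered several other questions from \cite{B}. He showed that a positive answer to Question 17 is consistent with ZFC, and asked whether any group of finite exponent fails to be ui. Conner, Corson and Kent \cite{CCK} recently proved that Grigorchuk's group is not ui. Their method needs a group that is residually of finite exponent and has an abelian subgroup of infinite exponent. So it applies neither to Burnside groups nor to simple groups.

The problem is a special case of automatic continuity. Indeed, $\prod_nG_n$ is completely metrizable when the $G_n$ are discrete, and the kernel of its map to the ultraproduct is dense. The known theorems for completely metrizable domains, from Dudley \cite{Du} to \cite{CC,BC,CCK}, assume that the target has a suitable length function, root structure, geometry or residual property. For \emph{compact} domains there is a general theorem: Nikolov and Segal \cite{NS} proved, using the classification of finite simple groups, that every finitely generated abstract quotient of a compact group is finite. See \cite{Kr} for locally compact groups.

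\subsection*{New results}
Topological groups are Hausdorff, and homomorphisms and quotients are abstract. A \emph{chief factor} of $B$ is a minimal normal subgroup of a quotient of $B$.

\begin{mainthm}\label{A}
Let $B$ be a countable group that is ui, or is a quotient of a compact group, or is a quotient of a completely metrizable or locally compact group by a dense normal subgroup.
\begin{enumerate}
\item Every nonabelian chief factor of $B$ is finite. In particular, if $B$ is simple then $B$ is finite.
\item If $B$ is finitely generated then $B$ is finite.
\end{enumerate}
\end{mainthm}

The proof is elementary. Part (2) contains the theorem of Nikolov and Segal just quoted. It shows that infinite finitely generated Burnside groups are not ui, which answers Question 18(i) and Corson's question. Proposition~\ref{fsym} answers Question 18(ii) negatively for every infinite set. We also obtain the following two consequences.

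\begin{corollary}\label{auto}
Let $G$ be a completely metrizable or locally compact group.
\begin{enumerate}
\item Every homomorphism from $G$ onto a countably infinite simple group, or onto a finitely generated just-infinite group, has open kernel.
\item If $G$ is connected, every finitely generated quotient of $G$ is finite.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{prod}
Let $f\colon\prod_{i\in I}G_i\to B$ be a surjective homomorphism, where $B$ is finitely generated and $|I|$ is less than every uncountable measurable cardinal. Then for some finite $J\subseteq I$ the image of $\prod_{i\notin J}G_i$ in $B/Z(B)$ is finite.
\end{corollary}

A group is \emph{equationally compact} if every finitely solvable system of equations, with constants and in any number of variables, is solvable. The next theorem has no cardinality hypothesis. It answers Questions 16 and 17 positively in ZFC.

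\begin{mainthm}\label{Bthm}
For a group $B$ the following are equivalent.
\begin{enumerate}
\item $B$ is ui.
\item $B$ is a quotient of an equationally compact group.
\item For every nonprincipal ultrafilter $\U$ on $\omega$, $B$ is a quotient of an ultraproduct over $\U$.
\end{enumerate}
\end{mainthm}

We deduce Theorem~\ref{A} from a single algebraic property. A map $B^k\to B^l$ is \emph{polynomial} if each coordinate is a word in the variables and constants from $B$. A \emph{tower} is a sequence of polynomial maps $p_n\colon B^{k_{n+1}}\to B^{k_n}$ ($n\in\omega$). A \emph{thread} is a sequence $(x_n)$ with $x_n=p_n(x_{n+1})$ for all $n$. Call $B$ \emph{tower-complete} if every tower has a thread. This is a several-variable form of the Higman-completeness of Herfort and Hojka \cite{HH}, which goes back to Higman \cite{Hi}. Dixon and Esterle \cite{DE} used towers of entire maps in a similar way for Fr\'echet algebras.

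Our last theorem shows that tower-completeness is exactly the obstruction to automatic continuity. A group $\Gamma$ is \emph{cm-slender} if every homomorphism from a completely metrizable group to $\Gamma$ has open kernel. It is \emph{n-slender} if the same holds for the Hawaiian earring group (see \S\ref{sec:converse}). The locally compact analogue of slenderness was characterized in \cite{CV}. The equivalence of cm-slenderness and n-slenderness was known for countable abelian groups \cite{CC}.

\begin{mainthm}\label{C}
A countable group is tower-complete if and only if it is a quotient of a Polish group by a dense normal subgroup. For a countable group $\Gamma$ the following are equivalent: $\Gamma$ is cm-slender; $\Gamma$ is n-slender; $\Gamma$ has no nontrivial tower-complete subgroup.
\end{mainthm}

We write $x^g=g^{-1}xg$ and $[x,y]=x^{-1}y^{-1}xy$. Permutations act on the right.

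\section{Sources of tower-complete groups}

A quotient of a tower-complete group is tower-complete: lift the constants and project a thread.

\begin{lemma}\label{sources}
Compact groups and nonprincipal ultraproducts over $\omega$ are tower-complete.
\end{lemma}

\begin{proof}
An inverse limit of nonempty compact Hausdorff spaces is nonempty. For an ultraproduct, choose representatives of the constants. In coordinate $i$, put $x_n(i)=1$ for $n\ge i$, and compute $x_{i-1}(i),\dots,x_0(i)$ from the equations. The $n$th equation then holds in every coordinate $i>n$.
\end{proof}

\begin{lemma}\label{disc}
Let $G$ be completely metrizable or locally compact, and let $f$ be a homomorphism from $G$ to a countable group. Put $D(f)=\bigcap_U f(U)$, where $U$ runs over the neighborhoods of $1$. Then $D(f)$ is a tower-complete normal subgroup of $f(G)$, and $f^{-1}(D(f))$ is open. If $\ker f$ is dense, then $D(f)=f(G)$.
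\end{lemma}

\begin{proof}
By \cite[Proposition 3.5]{CC} there is an open neighborhood $V$ of $1$ such that $f(U)=f(V)$ for all neighborhoods $U\subseteq V$ of $1$. Thus $D(f)=f(V)$. Choosing $U$ with $UU^{-1}\subseteq V$, or with $U^g\subseteq V$, shows that this is a normal subgroup of $f(G)$. Its preimage contains $V$, so is open. The last assertion is clear.

Take a tower over $D(f)$. Write $p_n(x)=w_n(x;a_n)$, where $a_n$ is the tuple of constants and $w_n$ is a tuple of words without constants. Then $w_n(1;1)=1$, and $a_n$ has lifts $g_n$ arbitrarily close to $1$. It suffices to choose the lifts so that the equations $x_n=w_n(x_{n+1};g_n)$ have a solution with $x_n\in V^{k_n}$.

In the locally compact case, recursively choose the $g_n$ and compact neighborhoods $K_n\subseteq V^{k_n}$ of $1$ with $w_n(K_{n+1};g_n)\subseteq K_n$. Then take a point of the inverse limit.

In the metrizable case, fix a complete metric $d$ and use the maximum metric on tuples. Let $V$ contain the closed $\varepsilon$-ball about $1$. Given $g_0,\dots,g_{m-1}$, put $x_n^{(m)}=1$ for $n\ge m$ and $x_n^{(m)}=w_n(x_{n+1}^{(m)};g_n)$ for $n<m$. If $g_m$ were $1$, we would have $x_n^{(m+1)}=x_n^{(m)}$ for all $n$. So by continuity we can choose the lift $g_m$ with $d(x_n^{(m+1)},x_n^{(m)})<2^{-m-1}\varepsilon$ for all $n\le m$. The limits $x_n=\lim_m x_n^{(m)}$ form the required solution.
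\end{proof}

It therefore suffices to prove Theorem~\ref{A} for countable tower-complete groups.

\section{Implicit functions}

In this section $B$ is tower-complete. We enlarge the class of polynomial maps in such a way that towers still have threads.

An \emph{acyclic system} consists of countably many variables and equations $v=f_v(v_1,\dots,v_r)$, at most one for each variable $v$, such that the graph with arrows $v\to v_j$ has no directed cycle. Infinite directed paths are allowed. A variable that is not the left side of an equation is \emph{free}. The system is \emph{polynomial} if all the $f_v$ are polynomial.

\begin{lemma}\label{acyclic}
Every acyclic polynomial system has a solution in $B$, with any prescribed values for the free variables.
\end{lemma}

\begin{proof}
Impose the prescribed values by adding equations with constant right sides. Exhaust the variables by finite sets $V_0\subseteq V_1\subseteq\cdots$. Let $S_n\subseteq B^{V_n}$ be the solution set of the equations all of whose variables lie in $V_n$. By acyclicity, $S_n$ is the graph of a polynomial map in those variables of $V_n$ that are not left sides of these equations. This identifies $S_n$ with some $B^{k_n}$, and the restriction maps $S_{n+1}\to S_n$ become polynomial. A thread gives a solution.
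\end{proof}

Call $c\colon B^r\to B$ \emph{implicit} if some acyclic polynomial system has free variables $x_1,\dots,x_r$ and a variable $y$ such that $y=c(x_1,\dots,x_r)$ in every solution. The other variables need not be determined by the $x_j$. A map to $B^l$ is implicit if its coordinates are. Polynomial maps are implicit.

\begin{lemma}\label{implicit}
Consider an acyclic system whose right sides are implicit.
\begin{enumerate}
\item It has a solution, with any prescribed values for the free variables. In particular, every tower of implicit maps has a thread.
\item If $x_1,\dots,x_r$ are free and $y=c(x_1,\dots,x_r)$ in every solution, then $c$ is implicit. In particular, composites of implicit maps are implicit.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace each equation $v=f_v(v_1,\dots,v_s)$ by a fresh copy of a polynomial system defining $f_v$, with distinguished variables $x'_1,\dots,x'_s,y'$, together with the equations $x'_j=v_j$ and $v=y'$. A directed cycle in the new system would either lie in one copy or yield a cycle in the old system. So the new system is acyclic and polynomial. Free variables remain free, and every solution restricts to a solution of the old system. Both assertions follow.
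\end{proof}

\section{Nonabelian chief factors are finite}

Let $B$ be countable and tower-complete, with a nonabelian chief factor $N$. Passing to a quotient, we may assume that $N$ is a minimal normal subgroup of $B$. Then $N=[N,N]$ and $Z(N)=1$. After factoring out $C_B(N)$, we may also assume that $C_B(N)=1$. We keep these hypotheses throughout the section, and fix a list $b_0,b_1,\dots$ of all the elements of $B$.

Every nontrivial element of $N$ generates $N$ as a normal subgroup of $B$. Taking products of conjugates of $q^{\pm1}$ therefore gives:
\begin{quote}
$(*)$ If $q\colon B\to N$ is implicit, $q(b)\ne1$ and $a\in N$, then there is an implicit $q_a\colon B\to N$ such that $q_a(b)=a$, and $q_a(x)=1$ whenever $q(x)=1$.
\end{quote}

The next lemma is the main step. It is an infinite version of the commutator interpolation of Maurer and Rhodes \cite{MR}. We fix the value of a function at one point after another, while keeping an acceptable value available at all other points.

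\begin{lemma}[Selection]\label{select}
Let $f,g\colon B^2\to N$ be implicit. Say that $y$ is \emph{good for} $x$ if $f(x,y)\ne1$ and $g(x,y)\neq1$. Suppose that a finite set $T\subseteq N$ contains, for each $x\in B$, an element good for $x$. Then there is an implicit $c\colon B\to N$ such that $c(x)$ is good for $x$ for every $x\in B$.
\end{lemma}

\begin{proof}
We construct implicit maps $W_i\colon B\times B^{k_i}\to B$ and finite sets $T_i\subseteq N^{k_i}$ such that
\begin{equation}\label{inv}
\text{for every $x\in B$ there is $t\in T_i$ with $W_i(x,t)$ good for $x$.}
\end{equation}
Start with $k_0=1$, $W_0(x,t)=t$ and $T_0=T$.

At stage $i$, choose $\tau_i\in T_i$ with $W_i(b_i,\tau_i)$ good for $b_i$. The functions $f(x,W_i(x,\tau_i))$ and $g(x,W_i(x,\tau_i))$ are nontrivial at $b_i$. Use $(*)$ to make their values at $b_i$ noncommuting, and take the commutator. This gives an implicit $q\colon B\to N$ with $q(b_i)\ne1$ such that
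\[
q(x)\ne1\ \Longrightarrow\ W_i(x,\tau_i)\text{ is good for }x.
\]
For $a\in N$ put $u_a(x)=a\,q_a(x)^{-1}$, where $q_a$ is given by $(*)$ at $b_i$. Then $u_a(b_i)=1$, and $u_a(x)=a$ whenever $q(x)=1$.

Let $E\subseteq N$ be the finite set of all coordinates of the tuples $\tau_i^{-1}t$, for $t\in T_i$. As $N$ is perfect, there are $a_1,\dots,a_l\in N$ and a finite set $S\subseteq N^l$ containing the identity tuple, such that every element of $E$ equals $[a_1,s_1]\cdots[a_l,s_l]$ for some $s\in S$. (Use a separate block of commutators for each element of $E$, and put $s_j=1$ outside that block.) Define
\[
e(x,s)=[u_{a_1}(x),s_1]\cdots[u_{a_l}(x),s_l]\qquad(x\in B,\ s\in B^l).
\]
Put $k_{i+1}=lk_i$ and $T_{i+1}=S^{k_i}$, and define
\[
F_i\bigl(x,s^{(1)},\dots,s^{(k_i)}\bigr)=\tau_i\cdot\bigl(e(x,s^{(1)}),\dots,e(x,s^{(k_i)})\bigr).
\]
The map $F_i$ is implicit, takes values in $N^{k_i}$, and satisfies:
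\begin{enumerate}
\item[(a)] $F_i(b_i,s)=\tau_i$ for all $s\in B^{k_{i+1}}$;
\item[(b)] $F_i(x,1)=\tau_i$ for all $x\in B$;
\item[(c)] if $q(x)=1$, then $T_i\subseteq F_i(x,T_{i+1})$.
\end{enumerate}
Set $W_{i+1}(x,s)=W_i(x,F_i(x,s))$. Then \eqref{inv} holds at stage $i+1$: use (b) if $q(x)\ne1$, and (c) if $q(x)=1$.

Now consider the acyclic system
\[
t_i=F_i(x,t_{i+1})\qquad(i\in\omega),
\]
in which $x$ is free. In any solution, $t_0\in N$ and $t_0=W_i(x,t_i)$ for all $i$. If $x=b_i$, then $t_i=\tau_i$ by (a), so $t_0=W_i(b_i,\tau_i)$, which is good for $x$. Thus $t_0$ is a function $c(x)$ of $x$ alone. By Lemma~\ref{implicit}, $c$ is defined on all of $B$ and is implicit.
\end{proof}

\begin{lemma}\label{two}
There is an implicit $\chi\colon B\to N$ that takes exactly two values and is nonconstant on $N$.
\end{lemma}

\begin{proof}
Call an implicit map $\pi\colon B\to N$ \emph{admissible} if it is nonconstant on $N$. For $1\neq a\in N$, the map $\pi_0(x)=a^x$ is admissible. If $\pi$ is admissible and $c\colon B\to N$ is implicit with
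\begin{equation}\label{move}
\pi(c(x))\ne\pi(x)\quad\text{for all }x\in B,
\end{equation}
then $\pi\circ c$ is admissible, because it takes different values at $1$ and at $c(1)$.

Suppose that some admissible $\pi$ has $|\pi(N)|=2$. Apply Lemma~\ref{select} with $f(x,y)=g(x,y)=\pi(x)^{-1}\pi(y)$, taking for $T$ two points of $N$ with different $\pi$-values. We obtain $c\colon B\to N$ satisfying \eqref{move}, and $\chi=\pi\circ c$ works.

Otherwise, every admissible $\pi$ takes at least three values on $N$. Given such a $\pi$ and $s\in N$, apply Lemma~\ref{select} with $f(x,y)=\pi(x)^{-1}\pi(y)$ and $g(x,y)=s^{-1}\pi(y)$, taking for $T$ three points of $N$ with different $\pi$-values. Then $\pi\circ c$ is admissible and omits the value $s$.

List $N$ as $s_0,s_1,\dots$. Repeating this step gives implicit maps $c_n$ such that $\pi_{n+1}=\pi_n\circ c_n$ is admissible and omits $s_n$. Take a thread $x_n=c_n(x_{n+1})$. The element $\pi_0(x_0)$ of $N$ equals $\pi_{n+1}(x_{n+1})$, and so differs from $s_n$, for every $n$. This is a contradiction.
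\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(1)]
For $O\subseteq B$ and $a\in N$, let $\delta_{O,a}$ be the function equal to $a$ on $O$ and to $1$ elsewhere. Let $\mathcal A$ consist of the sets $O$ for which $\delta_{O,a}$ is implicit for some $a\in N\setminus\{1\}$. By $(*)$, it is then implicit for all $a\in N$. We have
\[
\delta_{B\setminus O,a}=a\,\delta_{O,a}^{-1},\qquad \delta_{O\cap O',[a,a']}=[\delta_{O,a},\delta_{O',a'}].
\]
So $\mathcal A$ is a Boolean algebra. It is invariant under left and right translations. Hence the relation of belonging to the same members of $\mathcal A$ is congruence modulo a normal subgroup $K$ of $B$. The two fibers of $\chi$ belong to $\mathcal A$, so $N\not\le K$. Therefore $K\cap N=1$, and $K\le C_B(N)=1$. It follows that any two disjoint finite subsets of $B$ are separated by a member of $\mathcal A$.

Suppose that $N$ is infinite. Given a finite $\Phi\subseteq B$, choose $a\in N\setminus\Phi^{-1}\Phi$. Then choose $O\in\mathcal A$ containing $\Phi$ and disjoint from $\Phi a^{-1}$. The implicit map
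\[
r(x)=x\,\delta_{O,a}(x)
\]
takes no value in $\Phi$, and each of its fibers has at most two points.

We can thus choose implicit maps $r_0,r_1,\dots$ with finite fibers, such that $r_n$ takes no value in the finite set $(r_0\circ\dots\circ r_{n-1})^{-1}(b_n)$. A thread $x_n=r_n(x_{n+1})$ has $x_0\ne b_n$ for every $n$, which is impossible. So $N$ is finite.

The assertion about simple groups follows, since abelian simple groups are finite.
\end{proof}

\section{Finitely generated tower-complete groups are finite}

\begin{proof}[Proof of Theorem~\ref{A}(2)]
Suppose that $B$ is infinite, finitely generated and tower-complete. Subgroups of finite index in $B$ are finitely generated, so Zorn's lemma gives a normal subgroup maximal among those of infinite index. Passing to the quotient, we may assume that $B$ is just-infinite. Every nontrivial normal subgroup then has finite index, and so is infinite and finitely generated.

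Suppose first that $B$ has a nontrivial abelian normal subgroup $A$. Replacing $A$ by a power, we may assume $A\cong\mathbb Z^d$ with $d\geq 1$. Let $a$ be a basis element, and let $m\ge2$ be a multiple of $|B:A|$. For each $\varepsilon\in\{0,1\}^\omega$, solve $x_n=a^{\varepsilon_n}x_{n+1}^m$. All the $x_n$ lie in $A$, and in additive notation $x_0\equiv(\sum_{j<n}\varepsilon_jm^j)a \pmod{m^nA}$. So $x_0$ determines $\varepsilon$, which contradicts countability.

Hence $B$ has no nontrivial abelian normal subgroup. It follows that $C_B(M)=1$ for every nontrivial normal subgroup $M$, as otherwise $M\cap C_B(M)$ would be one. The intersection of all nontrivial normal subgroups is trivial, as otherwise it would be an infinite nonabelian chief factor. So the profinite topology on $B$ is Hausdorff. It has no isolated points, and polynomial maps are continuous.

For the rest of the proof, ``map'' means a polynomial map $B\to B$. By recursion on the ordinal $\alpha$, call a map $W$ \emph{$\alpha$-small} if every nonempty open set contains a nonempty open set $U$ such that either
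\begin{enumerate}
\item[(i)] $W$ is constant on $U$; or
\item[(ii)] for every map $\psi$ with $\psi(B)\subseteq U$, the map $W\circ\psi$ is $\beta$-small for some $\beta<\alpha$.
\end{enumerate}
Call $W$ \emph{large} if it is not $\alpha$-small for any $\alpha$. Both alternatives persist when $U$ shrinks or $\alpha$ increases. For $\alpha=0$, alternative (ii) is impossible, because constant maps into $U$ exist. For $\alpha>0$, (i) implies (ii), because constant maps are $0$-small.

\smallskip
\emph{Claim 1. If $W_1,\dots,W_r$ are $\alpha$-small, and $W$ is a map such that $W(x)$ is determined by $(W_1(x),\dots,W_r(x))$, then $W$ is $\alpha$-small.}

We use induction on $\alpha$. Inside a given nonempty open set, choose one $U$ that works for all the $W_j$. If $\alpha=0$, then $W$ is constant on $U$. If $\alpha>0$ and $\psi(B)\subseteq U$, then the finitely many maps $W_j\circ\psi$ are $\beta$-small for a common $\beta<\alpha$. By induction, so is $W\circ\psi$.

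\smallskip
\emph{Claim 2. The identity map is large.}

Otherwise, let $\alpha$ be least such that the identity is $\alpha$-small. There are no isolated points, so (ii) holds for some $U$. This set contains a coset $cM$ of a nontrivial normal subgroup $M=\gen{u_1,\dots,u_r}$. The maps $\psi_j(x)=c\,u_j^x$ take values in $U$, so they are $\beta$-small for a common $\beta<\alpha$. Since $C_B(M)=1$, their values determine $x$. By Claim~1 the identity is $\beta$-small, a contradiction.

\smallskip
\emph{Claim 3. If $W$ is large and $b\in B$, there is a map $\psi$ such that $W\circ\psi$ is large and omits $b$.}

Choose $\alpha$ such that every map that is not large is $\beta$-small for some $\beta<\alpha$. As $W$ is not $\alpha$-small, there is a nonempty open $U_0$ such that both (i) and (ii) fail for every nonempty open $U\subseteq U_0$. In particular $W$ is nonconstant on $U_0$, so $U=U_0\setminus W^{-1}(b)$ is nonempty and open. The failure of (ii) for this $U$ gives $\psi$.

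\smallskip
List $B$ as $b_0,b_1,\dots$. Claims 2 and 3 give maps $\psi_n$ such that $\psi_0\circ\dots\circ\psi_n$ is large and omits $b_n$. This tower has no thread, a contradiction.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary~\ref{auto}]
Let $f$ be the surjection, and apply Lemma~\ref{disc}. In (1), every nontrivial normal subgroup of the target is infinite, and is either simple or finitely generated. Such a group is not tower-complete. So $D(f)=1$, and $\ker f$ is open. In (2), the open subgroup $f^{-1}(D(f))$ is all of $G$, so the target is tower-complete and hence finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{prod}]
As $B$ is countable, \cite[Corollary 3]{B} shows that the map to $B/Z(B)$ factors through a finite product of ultraproducts of the $G_i$, over distinct ultrafilters $\U_1,\dots,\U_r$. Partition $I$ into sets $I_k\in\U_k$. By \cite[Lemma 4]{B}, $B/Z(B)$ is the direct product of the images $B_k$ of the groups $\prod_{i\in I_k}G_i$. Each $B_k$ is thus finitely generated, and it is the image of the ultraproduct over $\U_k$.

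If $\U_k$ is nonprincipal, it is not countably complete, by the hypothesis on $|I|$. Then $B_k$ is ui by \cite[Lemma 10]{B}, and so is finite. Take $J$ to consist of the points that define the principal $\U_k$.
\end{proof}

For countable $X$ the next result follows from Theorem~\ref{A}(1). We give a direct proof that covers all cardinalities.

\begin{proposition}\label{fsym}
For any infinite set $X$, the group of finitely supported permutations of $X$ is not tower-complete. Hence it is not ui.
\end{proposition}

\begin{proof}
Label seven points of $X$ by $1,\dots,7$. For a transposition $\sigma$ put
\[
h(\sigma)=\Bigl[\,\bigl[[\sigma,(1\,2)],(1\,4)\bigr],\ \bigl[[\sigma,(1\,3)],(1\,5)\bigr]\,\Bigr].
\]
This is trivial unless $\sigma$ commutes with neither $(1\,2)$ nor $(1\,3)$, that is, unless $\sigma=(2\,3)$ or $\sigma=(1\,z)$ with $z\ne2,3$. For $z\notin\{1,\dots,5\}$, the $3$-cycle $[(1\,z),(1\,2)]$ sends $1$ to $2$ and fixes $4$. The same calculation applies to $(1\,3)$, so
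\[
h\bigl((1\,z)\bigr)=\bigl[(2\,4)(1\,4),\,(3\,5)(1\,5)\bigr]\ne1 .
\]
Thus $h(\sigma)$ is always an even permutation of $\{1,\dots,5\}$. Moreover $h((1\,6))\ne1$ and $h((6\,7))=1$.

Write $\|x\|$ for the size of the support of $x$. Given $n$, choose $2n+1$ disjoint blocks of seven points, with union $Y$. Let $h_j(x)=h((1\,6)^x)$, computed with the labels of block $j$. Let $a\in\operatorname{Alt}(Y)$ be such that $a^{-1}$ acts as $(1\,6\,7)$ on every block. Define $e(x)=a$ if $h_j(x)\ne1$ for at least $n+1$ indices $j$, and $e(x)=1$ otherwise. Every function $A^k\to A$ on a finite nonabelian simple group $A$ is polynomial \cite{MR}. The $h_j$ take values in $\operatorname{Alt}(Y)$, so $e$ is polynomial.

Put $r(x)=x\,e(x)$. We claim that $\|r(x)\|>n$ for all $x$. Otherwise $r(x)$ fixes at least $n+1$ blocks pointwise. If $e(x)=1$, then $x$ fixes these blocks pointwise, so $h_j(x)\ne1$ for each of them. If $e(x)=a$, then $x$ agrees with $a^{-1}$ on these blocks, so $h_j(x)=1$ for each of them. Both cases contradict the definition of $e$. Also $\|r(x)\|\ge\|x\|-\|a\|$.

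We can therefore choose polynomial maps $r_i$ and constants $C_i$ with
\[
\|r_i(x)\|>i+C_0+\dots+C_{i-1},\qquad \|r_i(x)\|\ge\|x\|-C_i
\]
for all $x$. A thread of this tower would have $\|x_0\|>i$ for every $i$.
\end{proof}

\section{Independence of the ultrafilter}

A \emph{Diophantine formula} $\varphi(x,y)$ has the form $\exists z\,\Sigma(x,y,z)$, where $\Sigma$ is a finite system of equations without constants, and $y,z$ are tuples. We use two published theorems.
\begin{itemize}
\item Diophantine sets in a nonabelian free group $F$ of finite rank are equational \cite[\S2]{S8}. That is, for each Diophantine $\varphi$ there is a bound on the length of any strictly decreasing chain of sets $\bigcap_{i\le j}\varphi(F,b_i)$, $j=1,2,\dots$.
\item All nonabelian free groups have the same first-order theory \cite{KM,S6}.
\end{itemize}

\begin{proposition}\label{eqc}
If $F$ is a nonabelian free group of any rank, and $\U$ is a nonprincipal ultrafilter on $\omega$, then $E=F^\omega/\U$ is equationally compact.
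\end{proposition}

\begin{proof}
For each $\varphi$, the bound above is expressed by a first-order sentence, so it holds in $E$. Hence any intersection of sets $\varphi(E,b)$, with $\varphi$ fixed, equals a finite subintersection. There are countably many $\varphi$, so any intersection of Diophantine subsets of $E$ equals a countable subintersection. As $E$ is $\aleph_1$-saturated, every family of Diophantine subsets of $E$ with the finite intersection property has a common point.

Given a finitely solvable system over $E$, use Zorn's lemma to choose a maximal partial assignment of the variables that leaves it finitely solvable. Suppose that a variable $x$ is unassigned. For each finite subsystem, the values of $x$ in its solutions form a Diophantine set. These sets have the finite intersection property. A common point extends the assignment, a contradiction. So all variables are assigned, and we have a solution.
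\end{proof}

\begin{proof}[Proof of Theorem~\ref{Bthm}]
$(1)\Rightarrow(2)$. Choose a nonabelian free group $F$ that maps onto every $G_n$. Then $F^\omega/\U$ maps onto $\prod_nG_n/\U$, and Proposition~\ref{eqc} applies.

$(2)\Rightarrow(3)$. Let $E$ be equationally compact. Regard the multiplication table of $E^\omega/\U$ as a system of equations, with the elements of $E$ as constants and the other elements as variables. By \L o\'s's theorem it is finitely solvable in $E$. A solution is a retraction $E^\omega/\U\to E$.

$(3)\Rightarrow(1)$ is immediate.
\end{proof}

Products of equationally compact groups are equationally compact. So the class of ui groups is closed under arbitrary direct products.

\section{Realizing tower-complete groups as quotients}\label{sec:converse}

Let $G$ be a locally free group. Call $C\le G$ \emph{pure} if $C\cap H$ is a free factor of $H$ for every finitely generated $H\le G$. The following is a nonabelian analogue of the extension property of cotorsion groups.

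\begin{proposition}\label{extend}
If $C$ is pure in a locally free group $G$, and $B$ is tower-complete, then every homomorphism $C\to B$ extends to $G$.
\end{proposition}

We use the Kurosh subgroup theorem, in particular the fact that a subgroup $H$ of $A*A'$ has $(H\cap A)*(H\cap A')$ as a free factor. A directed union of free factors of a free group of finite rank is a free factor, because their ranks are bounded. So directed unions of pure subgroups are pure. Pure subgroups are malnormal, because free factors are. We also use two theorems about a free group $F$ of finite rank.
\begin{itemize}
\item The fixed subgroup of an automorphism of finite order is a free factor of $F$ \cite{DS}.
\item A tuple $(f_i)$ is part of a basis of $F$ if and only if its matrix of Fox derivatives $(\partial f_i/\partial x_j)$ has a right inverse over $\mathbb ZF$ \cite{Um}.
\end{itemize}

\begin{lemma}\label{freeover}
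If $C$ is pure in $G$ and $u$ is a finite tuple, then $\gen{C,u}=C*P$ with $P$ free of finite rank.
\end{lemma}

\begin{proof}
For finitely generated $H\le C$, write $\gen{H,u}=C_H*P_H$, where $C_H=C\cap\gen{H,u}$. Choose $H$ so that $P=P_H$ has least rank. For finitely generated $H'$ with $H\le H'\le C$, the map $C_{H'}*P\to\gen{H',u}$ is onto. Its domain has rank at most that of its image, so it is an isomorphism. Now take the union over $H'$.
\end{proof}

Every finitely generated subgroup of $G$ embeds in $\mathrm{SL}_2(\mathbb Q)$. Taking an ultraproduct, we may assume that $G\le\mathrm{SL}_2(\mathbb K)$ for a field $\mathbb K$. Fix a pure $C\le G$. Let $\mathcal M$ be a countable elementary submodel of a sufficiently large $H(\theta)$ that has $G$, $C$ and $\mathbb K$ as elements. Put $D=G\cap\mathcal M$, a countable subgroup.

\begin{lemma}\label{Dpure}
$D$ is pure in $G$.
\end{lemma}

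\begin{proof}
Let $H\le G$ be generated by a finite tuple $k$, and let $H_0\le H\cap D$ be finitely generated. It suffices to find a free factor of $H$ between $H_0$ and $H\cap D$, since $H\cap D$ is then a directed union of free factors.

Let $\xi$ be the tuple of matrix entries of $k$, and let $\mathfrak p$ be the ideal of its polynomial relations over $\mathbb K_0=\mathbb K\cap\mathcal M$. Choose a finitely generated subfield $\mathbb K_1\subseteq\mathbb K_0$ containing the entries of $H_0$ and the coefficients of a finite generating set of $\mathfrak p$. Then
\[
\mathbb K_0[\xi]=\mathbb K_0\otimes_{\mathbb K_1}\mathbb K_1[\xi].
\]
The field $\mathbb K_1$ and the ideal of relations of $\xi$ over $\mathbb K_1$ are finitely generated by elements of $\mathcal M$, so they belong to $\mathcal M$. By elementarity, there is a tuple $k'$ in $D$ whose entries $\xi'$ have exactly the same relations over $\mathbb K_1$. As $\xi'$ lies in $\mathbb K_0$, we get
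\[
\mathbb K_1[\xi',\xi]=\mathbb K_1[\xi']\otimes_{\mathbb K_1}\mathbb K_1[\xi].
\]
Exchanging the two factors induces an automorphism $\tau$ of the free group $\gen{k,k'}$ that exchanges $k$ and $k'$ and fixes $H_0$ pointwise. Its fixed subgroup is a free factor. So $H\cap\operatorname{Fix}(\tau)$ is a free factor of $H$. It contains $H_0$, and it lies in $\tau(H)=\gen{k'}\le D$.
\end{proof}

\begin{lemma}\label{join}
$\gen{C,D}$ is pure in $G$.
\end{lemma}

\begin{proof}
Let $K$ be generated by $D$ and finitely many other elements. By Lemmas \ref{freeover} and \ref{Dpure}, $K=D*P$, where $P$ has a finite basis $p$. Put $C_0=C\cap D$ and $C_1=C\cap K$. It suffices to show that $\gen{D,C_1}$ is a free factor of $K$. Indeed, for finitely generated $H$, the group $H\cap\gen{C,D}$ is then the directed union, over $K\ge H$, of the free factors $H\cap\gen{D,C\cap K}$ of $H$.

Suppose that $d^g\in C$, where $1\ne d\in D$ and $g\in K$. By elementarity, $d^{g'}\in C$ for some $g'\in D$. Malnormality gives $g'^{-1}g\in C$, so $g\in DC_1$. The Kurosh theorem therefore gives $C_1=C_0*Q$ with $Q$ free.

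Let $q$ be a finite tuple of distinct elements from a basis of $Q$. Write $q=w(h,p)$, where $h$ is a basis of a finitely generated subgroup of $D$. The tuple $(h,p)$ is a basis of the subgroup it generates. By elementarity, there is a tuple $p'$ in $D$ such that $(h,p')$ has the same property and $q'=w(h,p')$ lies in $C$, hence in $C_0$. Since $K=D*P$, the group $\Lambda=\gen{h,p',p}$ is free on these generators.

Write $C_1=\gen q*C_2$ with $C_0\le C_2$. Then $\gen q*(C_2\cap\Lambda)$ is a free factor of $C_1\cap\Lambda=C\cap\Lambda$, which in turn is a free factor of $\Lambda$. So $\Lambda$ has a basis that contains $q$, and in which $q'$ is written without using $q$. Let $\partial$ be the row of Fox derivatives with respect to the elements of $q$ in this basis. Put $\alpha=\partial w/\partial h$ and $\beta=\partial w/\partial p$. The chain rule gives
\begin{align*}
I=\partial q&=\alpha(h,p)\,\partial h+\beta(h,p)\,\partial p,\\
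0=\partial q'&=\alpha(h,p')\,\partial h+\beta(h,p')\,\partial p'.
\end{align*}
Apply the ring homomorphism $\mathbb Z\Lambda\to\mathbb Z\gen{h,p}$ that fixes $h$ and $p$ and sends $p'$ to $p$. Subtracting the two equations shows that $\beta(h,p)$ has a right inverse. Hence so does the Fox matrix
$\left(\begin{smallmatrix}I&0\\ \alpha&\beta\end{smallmatrix}\right)$
of $(h,q)$ with respect to $(h,p)$.

Thus $(h,q)$ is part of a basis of $\gen{h,p}$, and $D*\gen q$ is a free factor of $K$. In particular, the length of $q$ is at most the rank of $P$. So we may take $q$ to be a whole basis of $Q$, and then $\gen{D,C_1}=D*\gen q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extend}]
By Zorn's lemma we may assume that $f\colon C\to B$ extends to no larger pure subgroup. Suppose that $C\ne G$, and take $D=\{d_0,d_1,\dots\}$ as above. By elementarity $D\not\le C$, and $\gen{C,D}$ is pure by Lemma~\ref{join}. By Lemma~\ref{freeover}, $\gen{C,d_0,\dots,d_n}=C*P_n$, with $P_n$ free of some finite rank $k_n$. The extensions of $f$ to $C*P_n$ are parametrized by $B^{k_n}$, and restriction is a polynomial map $B^{k_{n+1}}\to B^{k_n}$. A thread extends $f$ to $\gen{C,D}$, a contradiction.
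\end{proof}

Let $F_n$ be free on $a_0,\dots,a_{n-1}$, and let $L=\varprojlim F_n$, where the bonding maps kill the last generator. This is a Polish group in which $a_n\to1$. The Hawaiian earring group $\mathbb H\le L$ consists of the elements in whose reduced coordinates each letter occurs a bounded number of times. Let $\mathbb H^s$ be its subgroup of elements using only the letters $a_n$ with $n\ge s$. A group is n-slender when every homomorphism from $\mathbb H$ to it kills some $\mathbb H^s$.

\begin{proof}[Proof of Theorem~\ref{C}]
Let $H\le L$ be finitely generated. The ranks of its images in the $F_m$ are nondecreasing and bounded. So the maps between these images are eventually isomorphisms, and $H$ embeds in $F_m$ for large $m$. Thus $L$ is locally free. Applying the same observation to $\gen{H,F_n}$ shows that $H\cap F_n$ is a free factor of $H$. Hence the free group $\bigcup_nF_n$ is pure in $L$.

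Let $B$ be countable and tower-complete. Send the $a_n$ to a sequence in which every element of $B$ occurs infinitely often. By Proposition~\ref{extend}, this extends to a homomorphism $L\to B$. Every neighborhood of $1$ maps onto $B$, so the kernel is dense. Together with Lemma~\ref{disc}, this proves the first assertion. Every $\mathbb H^s$ also maps onto $B$. So if $B\ne1$, a group containing $B$ is neither cm-slender nor n-slender.

Conversely, let $\Gamma$ be countable with no nontrivial tower-complete subgroup. It is cm-slender by Lemma~\ref{disc}. Let $f\colon\mathbb H\to\Gamma$ be a homomorphism. By a standard argument, the subgroups $f(\mathbb H^s)$ stabilize. Otherwise we could choose $s_0<s_1<\cdots$ and $h_j\in\mathbb H^{s_j}$ with $f(h_j)\notin f(\mathbb H^{s_{j+1}})$. The products $h_0^{\varepsilon_0}h_1^{\varepsilon_1}\cdots$, for $\varepsilon\in\{0,1\}^\omega$, would then have distinct images.

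Let $f(\mathbb H^s)$ be the stable image, and take a tower $w_n(\,\cdot\,;c_n)$ over it. Lift the constants $c_n$ to a tuple $g_n$ in $\mathbb H^{s+n}$. The approximations $x_n^{(m)}$ from the proof of Lemma~\ref{disc} converge in $L$. Their limits satisfy $x_n=w_n(x_{n+1};g_n)$, and $x_n$ uses only letters of index at least $s+n$. For each $m>n$, the tuple $x_n$ is given by fixed words in $g_n,\dots,g_{m-1}$ and $x_m$. So each letter occurs boundedly often in $x_n$, and $x_n$ lies in $\mathbb H^s$. Applying $f$ gives a thread. Thus $f(\mathbb H^s)$ is tower-complete, hence trivial, and $\Gamma$ is n-slender.
\end{proof}

\section{Limits of the results}

Countability is needed in Theorem~\ref{A}(1), since $\mathrm{SO}(3)$ is compact and simple. The word ``nonabelian'' is needed too. Let $k$ be a countable algebraically closed field, and let $B=k\rtimes k^\times$, which has the infinite chief factor $k$. Given a tower over $B$, its projection to $k^\times$ has a thread, because divisible abelian groups are equationally compact. Over that thread we have a tower of affine maps between finite-dimensional $k$-spaces. The images in each space stabilize, so this tower also has a thread. Hence $B$ is tower-complete, and by Theorem~\ref{C} it is a quotient of a Polish group by a dense normal subgroup.

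We do not settle whether every countable torsion-free group not containing $\mathbb Q$ is n-slender (see \cite{Co2}). By Theorem~\ref{C}, that question and its analogue for cm-slenderness are equivalent to a single algebraic one: must every nontrivial countable torsion-free tower-complete group contain $\mathbb Q$?

\end{document}
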